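\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Fuk}{\operatorname{Fuk}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Exotic symplectic Calabi--Yau hypersurfaces}
\author{Claude}
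\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth hypersurface of degree $(2,2,3)$ in $\PP^1\times\PP^1\times\PP^2$, a simply connected Calabi--Yau threefold, carries infinitely many pairwise non-symplectomorphic symplectic forms. They lie in one cohomology class and are deformation equivalent to a K\"ahler form, so they have $c_1=0$ and the same Gromov--Witten invariants. The new forms have no algebraic mirror: their Fukaya categories have no split-generator.

The proof is in three steps. By tailoring the hypersurface, we find in it a product of a two-torus with a disk cotangent bundle of the two-sphere. By regluing this product, we obtain a loop of Lagrangians which returns with its grading shifted. By analytic continuation of Floer cohomology along the loop, we turn the shift into a divisibility of intersection numbers.
\end{abstract}

\maketitle

\tableofcontents

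\section{Introduction}

Homological mirror symmetry trades a symplectic manifold for an algebraic variety. We know the two sides very unequally. Varieties come in finite-dimensional families, whereas we can rarely say how many symplectic forms a given manifold carries. Proofs of mirror symmetry avoid this difficulty by starting from a form which is already understood. For Calabi--Yau hypersurfaces in toric varieties, Gammage and Shende \cite{GS} start from the K\"ahler form, delete the toric boundary, and cut what remains into pieces with toric mirrors. In many cases the closed hypersurface has since been reached by deformation \cite{GHHPS}.

We ask whether the choice of form matters. Let $X$ be a simply connected Calabi--Yau threefold with K\"ahler form $\omega$. Let $\omega'$ be a cohomologous symplectic form which is \emph{deformation equivalent} to $\omega$, meaning that the two are joined by a path of symplectic forms whose class is allowed to vary. Then $\omega'$ has a $\ZZ$-graded Fukaya category. It also has the same Gromov--Witten invariants as $\omega$, so enumerative mirror symmetry assigns it the same mirror. In decreasing order of optimism, one might hope that:

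\begin{enumerate}
\item \label{hope1} The forms $\omega$ and $\omega'$ are symplectomorphic.
\item \label{hope2} Their Fukaya categories are equivalent.
\item \label{hope3} The Fukaya category of $\omega'$ is the derived category of some algebraic variety.
\end{enumerate}

The first is a six-dimensional version of the uniqueness question for symplectic forms on the K3 surface; compare \cite{Don2}. The third says that having a mirror is a feature of symplectic Calabi--Yau geometry and not only of K\"ahler geometry. We will show that (\ref{hope1}) fails infinitely often, and that (\ref{hope3}) fails too, already for a hypersurface in a product of projective spaces. Thus (\ref{hope2}) is incompatible with homological mirror symmetry for $\omega$.

\begin{theorem}\label{main}
Suppose that:
\begin{itemize}
\item $X\subset\PP^1\times\PP^1\times\PP^2$ is a smooth hypersurface of degree $(2,2,3)$;
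\item $\omega$ is the restriction to $X$ of a K\"ahler form with integral class which gives the two factors $\PP^1$ the same area.
\end{itemize}
Then there are symplectic forms $\omega_0=\omega,\omega_1,\omega_2,\dots$ on $X$ with the following properties.
\begin{enumerate}
\item[(a)] Each $\omega_k$ is cohomologous and deformation equivalent to $\omega$. It is a $C^\infty$ limit of forms, each of which is K\"ahler for some complex structure.
\item[(b)] For $k>0$, the form $\omega_k$ is not symplectomorphic to $\omega$. Each symplectomorphism class contains only finitely many of the $\omega_k$. All but finitely many of the $\omega_k$ are not K\"ahler for any complex structure.
\item[(c)] For $k>0$, the split-closed derived Fukaya category $\Fuk(X,\omega_k)$ has no split-generator. In particular it is not equivalent to $\Coh(Y)$ or $\Perf(Y)$ for any separated scheme $Y$ of finite type over a field of characteristic zero.
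\end{enumerate}
\end{theorem}

A few words on the proof. The forms $\omega_k$ come from a surgery which resembles Luttinger's, with a family of Lagrangian two-spheres in place of a Lagrangian torus. The surgery becomes trivial as soon as the spheres are given a little area. This yields (a), and it explains why no deformation invariant can tell the forms apart.

For (b) and (c) we use the Lagrangian Floer theory of Fukaya, Oh, Ohta and Ono \cite{FOOO}, with its virtual foundations; Section~\ref{sec:floer} lists exactly what we take from it. We never count a holomorphic curve, and we assume no case of mirror symmetry. The invariant which emerges is elementary to state. For instance, Lagrangian spheres span $H_3(X;\QQ)$ for the form $\omega$, but not for $\omega_k$ when $k>0$.

Section~\ref{sec:approach} describes the strategy and proves Theorem~\ref{main}, granting three statements. These are established in Sections~\ref{sec:surgery}--\ref{sec:along}.

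\section{Our approach to exotic symplectic forms}\label{sec:approach}

\subsection{An illustration on the torus}

Give the two-torus coordinates $(p,\theta)$, with $p\in\RR/\ZZ$. Grade it, not by a constant volume form, but by one whose phase turns $k>0$ times as $p$ goes once around. The circles $\{p=t\}$ can still be graded. However, if we grade them continuously in $t$, then the circle at $t+1$ is the circle at $t$ shifted by $2k$.

Let $G$ be another graded curve. Its Floer cohomology with $\{p=t\}$ should vary analytically with $t$, and so have a generic graded dimension. This dimension is then invariant under a shift by $2k$, hence zero. So $G$ has intersection number zero with $\{p=t\}$. If $G$ is only graded modulo $2N$, the generic Floer cohomology need not vanish, but it is spread evenly over the residues, and the intersection number is divisible by $N/\gcd(N,k)$.

On the torus this is a statement about a badly chosen grading. A simply connected manifold has only one grading. Nevertheless it may contain a torus along which that grading turns, and we will see that a surgery can put such a torus there.

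\subsection{Tubes}\label{sec:tubes}

Let $F_R\subset T^*S^2$ be the disk bundle of radius $R$ for the round metric, and let $S\subset F_R$ be the zero section. Let $\TT=\RR/\ZZ\times\RR/A\ZZ$, with symplectic form $dp\wedge d\theta$. The canonical bundle of $\TT$ has a translation invariant trivialization, and that of $F_R$ has a unique homotopy class of trivializations. We call their product the \emph{product trivialization} on $\TT\times F_R$.

Throughout, $Z$ is a closed symplectic six-manifold with $c_1(Z)=0$ and $H^1(Z;\ZZ)=0$. Its canonical bundle has a unique trivialization up to homotopy, which we use for all gradings.

\begin{defn}
A \emph{tube of twist $k\ge 0$} in $Z$ is a symplectic embedding $\TT\times F_R\hookrightarrow Z$, for some $A,R>0$, such that the trivialization of $Z$ restricts, up to homotopy, to $e^{\pm2\pi ikp}$ times the product trivialization.
\end{defn}

Symplectomorphisms carry tubes to tubes of the same twist. A tube contains the Lagrangians
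\[
L_t=\{p=t\}\times S\quad(t\in\RR),\qquad K=\{\theta=0\}\times S,
\]
all diffeomorphic to $S^1\times S^2$. We orient them as products, and give them the spin structure defined by the product framing along the circle factor. Three facts follow from the definition, since the Maslov class measures the winding of the squared volume form.
\begin{itemize}
\item Each $L_t$ has Maslov class zero. If we grade the family continuously, then
\begin{equation}\label{eq:shift}
L_{t+1}=L_t[\pm2k].
\end{equation}
\item The Maslov class of $K$ is $2k$ times a generator of $H^1(K;\ZZ)$.
\item The sphere $S$ has self-intersection $-2$ in $F_R$, so
\begin{equation}\label{eq:two}
K\cdot L_t=\pm2.
\end{equation}
\end{itemize}

\subsection{Floer theory}\label{sec:floer}

Let $\Lambda$ be the Novikov field over $\CC$ in the variable $q$. Write $\Lambda_0$ for its valuation ring and $\Lambda_+$ for the maximal ideal. Our Lagrangians are closed, connected, embedded and spin. Such a Lagrangian can be graded modulo $2N$ when its Maslov class $\mu$ is divisible by $2N$. We only need $N\geq2$ and $N=0$, the latter meaning a $\ZZ$-grading.

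We use the following from \cite[Chapters 3--5 and 8]{FOOO}.

\begin{enumerate}
\item[(F1)] A Lagrangian $L$ determines a unital gapped filtered $A_\infty$ structure
\[
\fm_j=\sum_\beta q^{\omega(\beta)}\fm_{j,\beta}
\]
on $H^*(L;\Lambda_0)$, where $\fm_{j,\beta}$ has degree $2-j-\mu(\beta)$ and $\fm_{1,0}=0$. Different auxiliary choices give isomorphic structures. A symplectomorphism $\psi$ preserving $L$ and the sign conventions for its disks induces an automorphism $\ff$. The components $\ff_{j,\beta}$ have degree $1-j-\mu(\beta)$, the linear term of energy zero is $\psi^*$, and $\ff_0$ has positive energy.
\end{enumerate}

A \emph{bounding cochain} is an element $b\in H^1(L;\Lambda_+)$ with $\sum_j\fm_j(b,\dots,b)=0$. The isomorphisms in (F1) induce bijections between sets of bounding cochains. A \emph{brane} is a graded Lagrangian with a bounding cochain. A Lagrangian three-sphere is a $\ZZ$-graded brane with $b=0$, because it has $H^1=H^2=0$.

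\begin{enumerate}
\item[(F2)] Two branes $(G,b')$ and $(L,b)$ graded modulo $2N$ have a $\ZZ/2N$-graded Floer cohomology over $\Lambda$. If they are transverse, it is the cohomology of a complex generated by $G\cap L$, with differential
\[
x\longmapsto\sum_{\beta,i,j}q^{\omega(\beta)}\,\fn_{i,j,\beta}(b',\dots,b',x,b,\dots,b).
\]
Its Euler characteristic is $\pm G\cdot L$. It is invariant under changes of auxiliary choices and under Hamiltonian isotopies, the bounding cochains being carried along. The Floer cohomology of $(L,b)$ with itself is computed by a differential on $H^*(L;\Lambda)$ for which $1$ is a cocycle.
\end{enumerate}

In particular, a $\ZZ$-graded brane has nonzero Floer cohomology with itself, since there is nothing in degree $-1$ to bound $1$. The objects of the Fukaya category are the $\ZZ$-graded branes. All we use about it is that its cohomological morphism spaces are the groups in (F2).

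The last input is a property of the construction known as Fukaya's trick; see \cite{Fuk}, and also \cite{Tu, Ab2}.

\begin{enumerate}
\item[(F3)] Let $\omega^t$ be a compact family of symplectic forms which all tame one almost complex structure $J$, and for which the given submanifolds are all Lagrangian. Then the same operations $\fm_{j,\beta}$ and $\fn_{i,j,\beta}$ serve for every $t$, with weights $q^{\omega^t(\beta)}$. The same holds for the comparison maps attached to a path of almost complex structures.
\end{enumerate}

The reason is that the moduli spaces depend only on $J$. Apart from the weights, the symplectic form enters only through the energy truncations used in the inductive construction of the operations. The areas $\omega^t(\beta)$ of $J$-holomorphic curves are uniformly comparable, so the truncations for different $t$ are cofinal in one another.

\subsection{Proof of Theorem \ref{main}}

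We first state the three results which occupy the rest of the article. The first provides a place to operate.

\begin{quote}
{\bf The manifold $(X,\omega)$ contains a tube of twist zero, and its Lagrangian spheres span $H_3(X;\QQ)$ (Props.~\ref{prop:tube} and \ref{prop:spheres}).}
\end{quote}

The second is the surgery.

\begin{quote}
{\bf If $(Z,\omega)$ contains a tube of twist zero, then for each $k>0$ there is a form $\omega_k$ on $Z$, cohomologous and deformation equivalent to $\omega$, which contains a tube of twist $k$. If $\omega$ is K\"ahler and $h^{2,0}=0$, then $\omega_k$ is a limit of K\"ahler forms (Props.~\ref{prop:twist} and \ref{prop:deform}).}
\end{quote}

The third makes the illustration precise.

\begin{quote}
{\bf In a tube of twist $k>0$, every $L_t$ underlies a $\ZZ$-graded brane, and for $k\ge2$ the Lagrangian $K$ underlies a brane graded modulo $2k$ (Lem.~\ref{lem:unobs}). Any finite set of $\ZZ$-graded branes has zero Floer cohomology with some brane on some $L_t$. If $G$ is a brane graded modulo $2N$, then $G\cdot L_t$ is divisible by $N/\gcd(N,k)$ (Prop.~\ref{prop:div}).}
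\end{quote}

For $N=0$, the last assertion means that $G\cdot L_t=0$.

By the Lefschetz hyperplane theorem and adjunction, $X$ is simply connected and has $c_1=0$ and $h^{2,0}=0$. So the first two statements give forms $\omega_k$ satisfying (a).

We turn to (b). Let $k>0$. In $(X,\omega_k)$ the class $[L_t]$ is rationally nonzero by \eqref{eq:two}, and it has intersection number zero with every Lagrangian sphere. So these spheres do not span $H_3(X;\QQ)$, and $\omega_k$ is not symplectomorphic to $\omega$.

Now fix a symplectic manifold $Z$, and let $I$ be the set of $k\geq2$ for which $(X,\omega_k)$ is symplectomorphic to $Z$. Then $Z$ contains a tube of twist $k$ for every $k\in I$. Write $\ell_k,\kappa_k\in H_3(Z;\ZZ)$ for the classes of its Lagrangians $L_t$ and $K$. Taking $G$ to be the Lagrangian $K$ of one tube, and $L_t$ from another, we find
\[
\kappa_k\cdot\ell_k=\pm2,\qquad\qquad\kappa_k\cdot\ell_l\equiv0\mod\frac{k}{\gcd(k,l)}\qquad(k,l\in I).
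\]
The subgroup of $H_3(Z;\ZZ)$ generated by all the $\ell_l$ is generated by finitely many of them, say $\ell_{l_1},\dots,\ell_{l_m}$. Put $D=l_1\cdots l_m$. For any $k\in I$, the integer $k/\gcd(k,D)$ divides each $\kappa_k\cdot\ell_{l_i}$. Therefore it divides $\kappa_k\cdot\ell_k=\pm2$, and so $k$ divides $2D$. This shows that $I$ is finite.

Suppose that $\omega_k$ is K\"ahler for some complex structure. Then its class is that of an ample line bundle. As $c_1=0$, the Hilbert polynomial of this bundle is determined by $[\omega]^3$ and $p_1(X)\cdot[\omega]$, so it does not depend on $k$. By Matsusaka's theorem \cite{Mat}, polarized complex manifolds with a given Hilbert polynomial lie in finitely many connected families. By Moser's theorem, they give finitely many symplectomorphism classes. So only finitely many $k$ can occur, and (b) is proved.

Finally, any object of $\Fuk(X,\omega_k)$ is split-generated by finitely many branes. For $k>0$ these have zero Floer cohomology with some brane on some $L_t$. That brane is a nonzero object, so they do not split-generate it. Thus there is no split-generator. On the other hand, $\Perf(Y)$ has one by \cite{BvdB}, and the bounded derived category $\Coh(Y)$ has one by \cite{Rou}. This proves (c), and with it the theorem, subject to the three statements in bold. \qed

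\subsection{Other related work}

The closest precedent is Seidel's memoir \cite{Sflux}. He follows families of objects around symplectic mapping tori built from squared Dehn twists on a K3 surface. By blowing up along these mapping tori, he obtains simply connected manifolds of higher dimension which are deformation equivalent but not symplectomorphic. The idea that such a loop of Lagrangians is an invariant which Gromov--Witten theory cannot see is his. Kartal \cite{Kar} distinguishes open mapping tori by their wrapped Fukaya categories. We add three things: the mapping torus is put inside a simply connected Calabi--Yau threefold, the invariant is reduced to an intersection number, and a divisibility argument separates infinitely many forms.

The first cohomologous, deformation equivalent, non-symplectomorphic forms are due to McDuff \cite{McD}. Ruan \cite{Ruan} used Gromov--Witten invariants to distinguish deformation classes in dimension six. Many simply connected symplectic six-manifolds with $c_1=0$ are known to be non-K\"ahler for topological reasons; see Fine and Panov \cite{FP}. We know of no earlier example of infinitely many inequivalent forms within one cohomology class and one deformation class on a simply connected six-manifold.

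Our surgery is a relative of those in \cite{Lut, BK}. That it becomes trivial after a perturbation is the fragility of the squared Dehn twist, observed by Kronheimer and developed by Seidel \cite{Sdehn}. We use the same moment map calculation. The tube in $X$ is a symplectic counterpart of the elliptic ruled surfaces in Wilson's work on K\"ahler cones \cite{Wil}. We find it by the kind of tailoring used in \cite{Mik, Ab1, GS}.

For K\"ahler forms, mirror symmetry for closed Calabi--Yau manifolds is studied in \cite{GHHPS} for Batyrev pairs and in \cite{BH} for toric degenerations. Theorem~\ref{main} does not conflict with these works. It shows that their hypotheses cannot be weakened to a condition on the cohomology class and deformation class of the form.

\section{Surgery}\label{sec:surgery}

\subsection{The cotangent bundle of the sphere}

We write
\[
T^*S^2=\{(u,v)\in\RR^3\times\RR^3 : |u|=1,\ \langle u,v\rangle=0\}.
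\]
Let $\eta_0$ be its standard symplectic form, and let $\nu$ be the pullback of the area form of the sphere. The forms $\eta_s=\eta_0+s\nu$ are symplectic and invariant under $SO(3)$. The moment map is $\pm u\times v\pm su$, with signs depending on conventions. Its two terms are orthogonal, so its norm is
\[
h_s=\sqrt{|v|^2+s^2}.
\]
Where $h_s\ne0$, the $\eta_s$-Hamiltonian flow $\sigma^s_t$ of $h_s$ rotates $(u,v)$ through the angle $t$ about the axis given by the moment map. So it is a circle action of period $2\pi$ which preserves $|v|$. It depends smoothly on the point and on $s$, away from the locus $s=0$, $v=0$. For $s>0$ it is defined on all of $T^*S^2$. For $s=0$ it is the normalized geodesic flow on the complement of $S$.

\begin{lemma}\label{lem:wind}
Along an orbit, and with respect to the trivialization of the canonical bundle of $T^*S^2$, the complex determinant of $d\sigma^0_t$, $t\in[0,2\pi]$, has winding number $\pm1$.
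\end{lemma}

\begin{proof}
There is a standard symplectomorphism $T^*S^2\setminus S\cong(\CC^2\setminus0)/\pm1$ under which $\sigma^0_t$ is multiplication by $e^{\pm it/2}$. This multiplies $dz_1\wedge dz_2$ by $e^{\pm it}$. As $H^1(\RR\PP^3;\ZZ)=0$, the trivialization $dz_1\wedge dz_2$ is homotopic to the given one.
\end{proof}

We will also use the Dehn twist $\tau$ of $(T^*S^2,\eta_0)$. This is a symplectomorphism which can be supported arbitrarily near $S$, and which restricts to the antipodal map of $S$ \cite{Sdehn}.

\subsection{Regluing a tube}

Let $(Z,\omega)$ contain a tube $\TT\times F_{3R}$ of twist zero. Since $H^2(\RR\PP^3;\RR)=0$, the form $\nu$ is exact away from $S$. By cutting off a primitive, we get a closed form on $F_{3R}$ which equals $\nu$ on $F_{2R}$ and vanishes near the boundary. Pull it back to the tube and extend it by zero to a closed form $\tilde\nu$ on $Z$. Fix $s_0>0$ such that $\omega+s\tilde\nu$ is symplectic for $0\le s\le s_0$.

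Let $U=\TT\times\{R<|v|<2R\}$. The function $2\pi k\,p\,h_s$ is defined on the cover of $U$ on which $p$ is real. Its time-one flow for $dp\wedge d\theta+\eta_s$ is
\begin{equation}\label{eq:Phi}
\Phi_{k,s}(p,\theta,x)=\bigl(p,\ \theta\pm2\pi k\,h_s(x),\ \sigma^s_{2\pi kp}(x)\bigr).
\end{equation}
Because $\sigma^s_{2\pi k}=\id$, this descends to a symplectomorphism of $U$.

\begin{defn}
The closed symplectic manifold $Z_{k,s}$ is obtained by gluing the \emph{inner piece} $(\TT\times\operatorname{int}F_{2R},\ dp\wedge d\theta+\eta_s)$ to the \emph{outer piece} $(Z\setminus(\TT\times F_R),\ \omega+s\tilde\nu)$ along $U$, using $\Phi_{k,s}$. We write $Z_k=Z_{k,0}$.
\end{defn}

\begin{proposition}\label{prop:twist}
The canonical bundle of $Z_k$ has a trivialization whose restriction to the inner piece is $e^{\pm2\pi ikp}$ times the product trivialization.
\end{proposition}

\begin{proof}
On the outer piece we use the trivialization of $Z$, which we may take to be the product trivialization over $U$. Its pullback by $\Phi_{k,0}$ differs from the product trivialization by a map $U\to S^1$. We must compute the class of this map in $H^1(U;\ZZ)=H^1(\TT;\ZZ)$.

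The map $\Phi_{k,0}$ commutes with translation in $\theta$, so the winding number in that direction is zero. For the other direction, fix $\theta$ and $x$, and consider the point $(p_0,\theta,x)$. Near it, $\Phi_{k,0}$ is the composition of $\id\times\sigma^0_{2\pi kp_0}$ with the time-one flow of $2\pi k(p-p_0)h_0$. The derivative of the latter at $(p_0,\theta,x)$ does not depend on $p_0$. So as $p_0$ goes from $0$ to $1$, the winding number is $\pm k$ by Lemma~\ref{lem:wind}.

Thus our map is homotopic to $e^{\pm2\pi ikp}$, which extends over the inner piece.
\end{proof}

\subsection{Deformation}

\begin{proposition}\label{prop:deform}
The manifold $Z_k$ is symplectomorphic to $(Z,\omega_k)$, for a form $\omega_k$ which is cohomologous and deformation equivalent to $\omega$. If $\omega$ is K\"ahler and $h^{2,0}=0$, then $\omega_k$ is a $C^\infty$ limit of forms, each K\"ahler for some complex structure.
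\end{proposition}

\begin{proof}
For $s>0$, formula \eqref{eq:Phi} defines a symplectomorphism of the whole inner piece. Applying it there, and the identity on the outer piece, gives a symplectomorphism
\[
g_s:Z_{k,s}\longrightarrow(Z,\omega+s\tilde\nu),
\]
depending smoothly on $s\in(0,s_0]$.

The manifolds $Z_{k,s}$ form a smooth fiber bundle over the closed interval $[0,s_0]$. Trivialize it, and identify the fiber with $Z$ by $g_{s_0}$. We obtain a smooth path of symplectic forms $\omega_{k,s}$ on $Z$, ending at $\omega+s_0\tilde\nu$. Set $\omega_k=\omega_{k,0}$. It is deformation equivalent to $\omega+s_0\tilde\nu$, hence to $\omega$.

In this trivialization the $g_s$ form an isotopy of $Z$ with $g_{s_0}=\id$. So $[\omega_{k,s}]=[\omega]+s[\tilde\nu]$ for $s>0$. By continuity, $[\omega_k]=[\omega]$.

If $\omega$ is K\"ahler and $h^{2,0}=0$, then $\tilde\nu$ is cohomologous to a closed real $(1,1)$-form $\nu'$. For small $s$, the form $\omega+s\nu'$ is K\"ahler, and the segment joining it to $\omega+s\tilde\nu$ consists of cohomologous symplectic forms. By Moser's theorem, $\omega_{k,s}$ is the pullback of a K\"ahler form by a diffeomorphism for all small $s>0$.
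\end{proof}

In particular $H^1(Z_k;\ZZ)=0$. So the trivialization in Proposition~\ref{prop:twist} is the unique one, and $(Z,\omega_k)$ contains a tube of twist $k$.

\section{The hypersurface}\label{sec:hyp}

\subsection{Tailoring}

\begin{proposition}\label{prop:tube}
The manifold $(X,\omega)$ of Theorem~\ref{main} contains a tube of twist zero.
\end{proposition}

\begin{proof}
For $\epsilon>0$, consider the quadric
\[
Q_\epsilon=\{x_1^2+x_2^2+x_3^2=\epsilon x_0^2\}\subset\PP^3.
\]
It is isomorphic to $\PP^1\times\PP^1$, with $\mathcal{O}(1)$ restricting to $\mathcal{O}(1,1)$. Give $M_\epsilon=Q_\epsilon\times\PP^2$ the restriction of a sum of multiples of the two Fubini--Study forms, chosen to represent the given K\"ahler class. Smooth hypersurfaces of degree $(2,2,3)$ form a connected family. By Moser's theorem, we may take $X$ to be any smooth anticanonical hypersurface in any $M_\epsilon$.

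Choose a general form $f(x,y)$ of bidegree $(2,3)$ on $\PP^3\times\PP^2$. Then $X_\epsilon=\{f=0\}\cap M_\epsilon$ is smooth for all small $\epsilon>0$. Work in the chart $x_0=1$, with $x\in\CC^3$, and write
\[
f(x,y)=f(0,y)+g(x,y).
\]
The cubic curve $C=\{f(0,y)=0\}\subset\PP^2$ is smooth. Both $g$ and its derivatives in $y$ are $O(|x|)$.

Let $\delta>0$ be small. Choose a function $\chi:\CC^3\to[0,1]$ which is supported in $|x|<\delta$, equals $1$ on some smaller ball $B$ about the origin, and satisfies $|x|\,|d\chi|\le\delta$. A cutoff which varies slowly in $\log|x|$ has these properties. For $a\in[0,1]$ put
\[
f_a=f-a\chi g.
\]
At a zero of $f_a$ with $|x|\le\delta$, the point $y$ is within $O(\delta)$ of $C$. So $|\partial_yf_a|$ is bounded below there by a positive constant, independent of $a$, $\epsilon$ and small $\delta$. On the other hand,
\[
|\bar\partial f_a|\le|d\chi|\,|g|=O(\delta).
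\]
The tangent spaces of $M_\epsilon$ contain all the $y$-directions. Hence, for small $\delta$, the restriction of $f_a$ to $M_\epsilon$ satisfies $|\bar\partial f_a|<|\partial f_a|$ along its zero set. That zero set is therefore a symplectic submanifold \cite{Don1}. By Moser's theorem, $X$ is symplectomorphic to $X'=\{f_1=0\}\cap M_\epsilon$.

Take $\epsilon$ so small that the real sphere $\{x\in\RR^3:|x|^2=\epsilon\}$ lies inside $B$. This sphere is Lagrangian in $Q_\epsilon$, being fixed by complex conjugation. Over $B$, the manifold $X'$ is the symplectic product $(Q_\epsilon\cap B)\times C$. A Weinstein neighborhood of the sphere gives an embedding $\TT\times F_R\hookrightarrow X'$. Here we identify $C$ with $\TT$ by a symplectomorphism isotopic to a linear identification.

It remains to compute the twist. The section $f_1$ of the anticanonical bundle of $M_\epsilon$ trivializes the canonical bundle of $X'$ by adjunction. Over $B$, this trivialization is the product of a holomorphic volume form on $Q_\epsilon\cap B$ with a holomorphic one-form on $C$. So the twist is zero.
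\end{proof}

\subsection{Vanishing cycles}

\begin{proposition}\label{prop:spheres}
The classes of Lagrangian spheres in $(X,\omega)$ span $H_3(X;\QQ)$.
\end{proposition}

\begin{proof}
Put $X$ in a Lefschetz pencil of hypersurfaces in $M=\PP^1\times\PP^1\times\PP^2$. The vanishing cycles span the kernel of $H_3(X;\QQ)\to H_3(M;\QQ)=0$ \cite{Lam}. The total space of the pencil is a K\"ahler submanifold of $M\times\PP^1$, and its K\"ahler form restricts to $\omega$ on $X$. Symplectic parallel transport therefore represents each vanishing cycle by a Lagrangian sphere \cite[Section 16]{Sbook}.
\end{proof}

\section{Floer theory along a tube}\label{sec:along}

In this section we fix a tube of twist $k>0$ in $Z$. We grade its Lagrangians $L_t$ continuously in $t\in\RR$.

\subsection{Unobstructedness}

The Lagrangians in the tube may bound holomorphic disks which travel far outside it. We cannot count these disks, but a symmetry forces their contributions to the obstruction to cancel.

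\begin{lemma}\label{lem:unobs}
Let $L$ be one of the $L_t$, or let $L=K$ and $k\ge2$. Then every $b\in H^1(L;\Lambda_+)$ is a bounding cochain.
\end{lemma}

\begin{proof}
Both $H^1(L)$ and $H^2(L)$ have rank one. We choose generators and regard their elements as scalars.

For every disk class $\beta$, either $\mu(\beta)=0$ or $|\mu(\beta)|\ge4$. The cohomology of $L$ lives in degrees $0$ to $3$. So only classes with $\mu(\beta)=0$ can contribute to an operation whose output has degree $1-\mu(\beta)$ or $2-\mu(\beta)$. In particular,
\[
P(b)=\sum_j\fm_j(b,\dots,b)
\]
takes values in $H^2(L)$. We write it as $\sum_\lambda q^\lambda P_\lambda(b)$, where the $P_\lambda$ are formal power series over $\CC$ and $\lambda$ runs over a discrete subset of $[0,\infty)$.

The symplectomorphism $\id\times\tau$ of the tube extends by the identity to a symplectomorphism $\psi$ of $Z$. It preserves $L\cong S^1\times S^2$, acting as the identity on the circle and as the antipodal map on the sphere. So $\psi^*=1$ on $H^1(L)$ and $\psi^*=-1$ on $H^2(L)$.

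Although $\psi$ reverses the orientation of $L$, it respects the signs of the operations. Indeed, it takes the product framing along a circle $S^1\times\{u\}$ to a product framing along $S^1\times\{-u\}$. So it takes our spin structure to the one obtained from it by a constant reflection of frames. Such a reflection reverses the orientation of $L$ and that of every moduli space of disks. The operations on cohomology are defined by pushing forward from these moduli spaces to $L$, and so are unchanged.

By (F1), $\psi$ induces an automorphism $\ff$. Write $\ff_*b=\sum_j\ff_j(b,\dots,b)$, which lies in $H^1(L)$ by the remark on degrees. The equation for an $A_\infty$ morphism reads
\[
P(\ff_*b)=\sum_{i,j}\ff_{i+j+1}(\underbrace{b,\dots,b}_{i},P(b),\underbrace{b,\dots,b}_{j}).
\]
Suppose that $P\neq0$, and let $\lambda$ be least such that $P_\lambda\ne0$. Comparing the coefficients of $q^\lambda$ gives
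\[
P_\lambda\bigl(b+O(b^2)\bigr)=\bigl(-1+O(b)\bigr)P_\lambda(b).
\]
So the lowest nonzero coefficient of $P_\lambda$ equals its own negative, a contradiction.
\end{proof}

From now on we identify the set of bounding cochains on $L_t$ with $\Lambda_+$. A change of auxiliary choices changes this identification by a bijection.

\subsection{Analytic continuation}

\begin{lemma}\label{lem:cont}
Let $G$ be a brane graded modulo $2N$. There is a finitely supported function $r:\ZZ/2N\to\ZZ_{\ge0}$ with the following property. For all but countably many $t\in\RR$, and for each such $t$ all but countably many $b\in\Lambda_+$,
\[
\dim\HF^i\bigl(G,(L_t,b)\bigr)=r(i)\quad\text{for all }i.
\]
\end{lemma}

\begin{proof}
It is enough to prove this for $t$ in some open interval around an arbitrary $t_0$. For the functions $r$ attached to overlapping intervals must agree, and countably many intervals cover $\RR$. Put $L=L_{t_0}$. After a Hamiltonian isotopy of $G$, we may assume that $G$ is transverse to $L$.

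We first replace the motion of $L_t$ by a motion of the symplectic form. Choose a smooth map $\rho:L\to\RR/\ZZ$ which is homotopic to $\theta/A$ and is zero near the finite set $G\cap L$. In a Weinstein neighborhood of $L$, the Lagrangian $L_t$ is the graph of $\pm(t-t_0)\,d\theta$. So for $t$ near $t_0$ it is Hamiltonian isotopic to the graph $L'_t$ of $\pm(t-t_0)A\,d\rho$.

We may take the neighborhood so thin that $G$ meets it only over the region where $\rho=0$. Translating its fibers by $\pm(t-t_0)A\,d\rho$, and cutting off, we get diffeomorphisms $\phi_t$ of $Z$. They are the identity near $G$, they take $L$ to $L'_t$, and $\phi_{t_0}=\id$. Both $G$ and $L$ are Lagrangian for $\omega^t=\phi_t^*\omega$. For a class $\beta$ of disks or strips with boundary on $G$ and $L$, Stokes' theorem gives
\begin{equation}\label{eq:flux}
q^{\omega^t(\beta)}=q^{\omega(\beta)}z^{m(\beta)},\qquad z=q^{\pm A(t-t_0)}.
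\end{equation}
Here $m(\beta)$ is the integral of $d\rho$ over the part of the boundary lying on $L$. It is an integer, because $\rho$ vanishes on $G\cap L$.

Choose $J$ tamed by $\omega$, and $\epsilon>0$ such that $J$ is tamed by $\omega^t$ for $|t-t_0|\le\epsilon$. By (F3), one collection of operations computes the Floer theory of $(G,L'_t)$, with respect to $(\phi_t)_*J$, for all these $t$. Only the weights change, according to \eqref{eq:flux}.

The disks on $G$ have $m(\beta)=0$, so the $A_\infty$ algebra of $G$ does not depend on $t$. Moreover the path of almost complex structures $(\phi_t)_*J$ pulls back to the constant path at $J$, so the comparison maps along it are the identity. The given bounding cochain of $G$ is thus represented by the same element for all $t$.

It follows that the Floer differential is a finite matrix whose entries are series
\[
\sum_{m\in\ZZ,\ j\ge0}c_{m,j}\,z^mb^j,\qquad c_{m,j}\in\Lambda.
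\]
By Gromov compactness for the forms $\omega^{t_0\pm\epsilon}$, these converge whenever $z$ has valuation in $[-A\epsilon,A\epsilon]$ and $b\in\Lambda_+$. The same is then true of the minors of the matrix.

Consider a nonzero series of this kind. For some $j$, the coefficient of $b^j$ is a nonzero Laurent series in $z$ which converges on a closed annulus. By Weierstrass preparation it has finitely many zeros. So for all but finitely many $t$, our series specializes to a nonzero power series in $b$ converging on $\Lambda_+$. That has finitely many zeros in each closed subdisk, hence countably many in all.

Apply this, in each degree, to a minor of largest size which is not identically zero. We find that the differential has constant rank in each degree, outside exceptional sets of the stated kind. By Lemma~\ref{lem:unobs} it squares to zero for every $t$ and $b$. The dimensions of its cohomology groups are determined by these ranks, and by (F2) they are the dimensions in the statement.
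\end{proof}

\subsection{Divisibility}

\begin{proposition}\label{prop:div}
Let $Z$ contain a tube of twist $k>0$.
\begin{enumerate}
\item Given finitely many $\ZZ$-graded branes $G_1,\dots,G_m$, there are $t$ and $b$ such that $\HF^*(G_j,(L_t,b))=0$ for all $j$. In particular $G_j\cdot L_t=0$.
\item If $G$ is a brane graded modulo $2N$, with $N\geq2$, then $G\cdot L_t$ is divisible by $N/\gcd(N,k)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $r$ be the function attached to a brane $G$ by Lemma~\ref{lem:cont}. Choose $t$ such that neither $t$ nor $t+1$ is exceptional. The Lagrangians $L_t$ and $L_{t+1}$ coincide, together with their spin structures, and by \eqref{eq:shift} their gradings differ by $\pm2k$. Choosing $b$ to be non-exceptional for both, we find that
\[
r(i+2k)=r(i)\quad\text{for all }i.
\]

If $N=0$, then $r$ is a finitely supported periodic function on $\ZZ$, so it vanishes. The exceptional sets for finitely many branes are countable, and $\RR$ and $\Lambda_+$ are not. This gives (1).

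If $N\geq2$, each orbit of translation by $2k$ on $\ZZ/2N$ has $N/\gcd(N,k)$ elements, all of the same parity. So $N/\gcd(N,k)$ divides
\[
\sum_i(-1)^ir(i)=\pm\,G\cdot L_t.
\]
This gives (2).
\end{proof}

All three statements used in the proof of Theorem~\ref{main} are now established.

\section{A look at the surgery in the mirror}

\subsection{Where the generator goes}

This subsection is heuristic, and none of the proofs above relies on it.

For an untwisted tube, the branes $(L_t,b)$, equipped also with local systems, are parametrized by the Tate curve $\Lambda^\times/q^{A\ZZ}$. We expect them to be mirror to sheaves on the rulings of an elliptic ruled surface. The surgery should cut the derived category along a circle in the Tate curve, and reglue it by an autoequivalence which shifts these sheaves. No algebraic family of complexes on a variety can come back shifted, and Theorem~\ref{main}(c) is the symplectic form of this obstruction.

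At the large volume limit, the Tate curve degenerates to a cycle of rational curves. This is the example with which Gammage and Shende illustrate their method \cite[Section 2.1]{GS}. On such a cycle the regluing can be done in the Zariski topology, and the resulting category still has a generator; compare \cite{Kar}. The picture, then, is that one may reglue the large volume limit freely, but that the generator need not survive the deformation away from it.

\subsection{The scope of the construction}

Outside Section~\ref{sec:hyp}, the hypersurface played almost no role. The proof of Theorem~\ref{main} gives the following.

\begin{theorem}
Let $(Z,\omega)$ be a closed symplectic six-manifold with $c_1=0$ and $H^1(Z;\ZZ)=0$ which contains a tube of twist zero. Then $Z$ carries infinitely many pairwise non-symplectomorphic forms, all cohomologous and deformation equivalent to $\omega$, whose Fukaya categories have no split-generator. \qed
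\end{theorem}

\begin{remark}
The existence of a tube is a real restriction. The class $E\in H^2(Z;\RR)$ dual to $\TT\times S$ satisfies $E\cdot[\omega]^2=0$ and $E^2\cdot[\omega]=\pm2A$. So $b_2(Z)\ge2$, and the method says nothing about the quintic threefold. It also cannot produce new deformation classes. Finally, we have shown that each symplectomorphism class contains finitely many of the $\omega_k$. We have not shown that it contains at most one.
\end{remark}

\begin{thebibliography}{GHHPS}

\bibitem[Ab1]{Ab1} M. Abouzaid, \emph{Homogeneous coordinate rings and mirror symmetry for toric varieties}, Geom. Topol. 10 (2006).

\bibitem[Ab2]{Ab2} M. Abouzaid, \emph{Family Floer cohomology and mirror symmetry}, Proceedings of the ICM, Seoul 2014, Vol. II.

\bibitem[BH]{BH} S. Bai and S. Haney, \emph{On intrinsic homological mirror symmetry for toric degenerations}, arXiv:2609.21720.

\bibitem[BK]{BK} S. Baldridge and P. Kirk, \emph{Coisotropic Luttinger surgery and some new symplectic 6-manifolds with vanishing canonical class}, Indiana Univ. Math. J. 62 (2013).

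\bibitem[BvdB]{BvdB} A. Bondal and M. Van den Bergh, \emph{Generators and representability of functors in commutative and noncommutative geometry}, Mosc. Math. J. 3 (2003).

\bibitem[Do1]{Don1} S. K. Donaldson, \emph{Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. 44 (1996).

\bibitem[Do2]{Don2} S. K. Donaldson, \emph{Two-forms on four-manifolds and elliptic equations}, in: Inspired by S. S. Chern, World Scientific, 2006.

\bibitem[FP]{FP} J. Fine and D. Panov, \emph{The diversity of symplectic Calabi--Yau 6-manifolds}, J. Topol. 6 (2013).

\bibitem[Fu]{Fuk} K. Fukaya, \emph{Cyclic symmetry and adic convergence in Lagrangian Floer theory}, Kyoto J. Math. 50 (2010).

\bibitem[FOOO]{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, Parts I and II, AMS/IP Studies in Advanced Mathematics 46, 2009.

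\bibitem[GS]{GS} B. Gammage and V. Shende, \emph{Mirror symmetry for very affine hypersurfaces}, Acta Math. 229 (2022).

\bibitem[GHHPS]{GHHPS} S. Ganatra, A. Hanlon, J. Hicks, D. Pomerleano and N. Sheridan, \emph{Homological mirror symmetry for Batyrev mirror pairs}, arXiv:2406.05272.

\bibitem[Ka]{Kar} Y. B. Kartal, \emph{Distinguishing open symplectic mapping tori via their wrapped Fukaya categories}, Geom. Topol. 25 (2021).

\bibitem[La]{Lam} K. Lamotke, \emph{The topology of complex projective varieties after S. Lefschetz}, Topology 20 (1981).

\bibitem[Lu]{Lut} K. M. Luttinger, \emph{Lagrangian tori in $\RR^4$}, J. Differential Geom. 42 (1995).

\bibitem[Ma]{Mat} T. Matsusaka, \emph{Polarized varieties with a given Hilbert polynomial}, Amer. J. Math. 94 (1972).

\bibitem[McD]{McD} D. McDuff, \emph{Examples of symplectic structures}, Invent. Math. 89 (1987).

\bibitem[Mi]{Mik} G. Mikhalkin, \emph{Decomposition into pairs-of-pants for complex algebraic hypersurfaces}, Topology 43 (2004).

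\bibitem[Ro]{Rou} R. Rouquier, \emph{Dimensions of triangulated categories}, J. K-Theory 1 (2008).

\bibitem[Ru]{Ruan} Y. Ruan, \emph{Symplectic topology on algebraic 3-folds}, J. Differential Geom. 39 (1994).

\bibitem[Se1]{Sdehn} P. Seidel, \emph{Lectures on four-dimensional Dehn twists}, in: Symplectic 4-manifolds and algebraic surfaces, Lecture Notes in Math. 1938, Springer, 2008.

\bibitem[Se2]{Sbook} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.

\bibitem[Se3]{Sflux} P. Seidel, \emph{Abstract analogues of flux as symplectic invariants}, M\'em. Soc. Math. Fr. 137 (2014).

\bibitem[Tu]{Tu} J. Tu, \emph{On the reconstruction problem in mirror symmetry}, Adv. Math. 256 (2014).

\bibitem[Wi]{Wil} P. M. H. Wilson, \emph{The K\"ahler cone on Calabi--Yau threefolds}, Invent. Math. 107 (1992).

\end{thebibliography}

\end{document}
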